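\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\def\ces{\mathcal C}
\def\sch{\mathcal S}
\def\lm{{L^1(m)}}
\def\op{\mathcal L(c_0,X)}

\begin{document}

\title[Optimal domains and the weak Banach-Saks property]
{Which optimal domains have \\ the weak Banach-Saks property?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the optimal domains of all positive operators into a Banach function space $X$ have the weak Banach-Saks property if and only if $X$ has this property and contains no copy of $c_0$. We also solve the corresponding problem for the subsequence splitting property, and characterize the Banach spaces $X$ such that $L^1$ of every $X$-valued measure has the weak Banach-Saks property.
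\end{abstract}

\maketitle

\section*{Introduction}

Curbera and Ricker studied in \cite{CR} when the \textit{optimal domain}
$$
[T,X]:=\big\{f\in L^0(\mu):T(|f|)\in X\big\},\qquad \|f\|_{[T,X]}:=\|T(|f|)\|_X,
$$
of a positive operator $T\colon L^\infty(\mu)\to X$ has the \textit{weak Banach-Saks property}. Here $\mu$ is a finite measure and $X$ is a Banach function space (B.f.s.). The property asks that each weakly null sequence have a \textit{Ces\`aro null} subsequence, that is, one whose arithmetic means tend to zero in norm. Their main result, \cite[Theorem 1]{CR}, assumes that $\mu$ is separable, that $X$ has the weak Banach-Saks property, and that $X$ and $X^*$ have the subsequence splitting property. It concludes that $[T,X]$ has both properties. These assumptions exclude $c_0$ from $X$ and from $X^*$, so they force $X$ to be reflexive.

The prototype is the Ces\`aro space $[\ces,L^p([0,1])]$, where $\ces f(x):=\frac1x\int_0^xf(y)\,dy$. It was treated by Astashkin and Maligranda, first directly, \cite{AM1}, and then by means of Bochner spaces, \cite{AM2}; for the latter spaces see Cembranos, \cite{Ce}. Direct sums of Banach spaces with respect to a sequence lattice having the Banach-Saks property were treated by Partington, \cite{Pa}, and Kryczka, \cite{Kr}.

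In this paper we find the exact conditions on $X$. Positive operators on $L^\infty(\mu)$ are always understood to satisfy $Tf_n\downarrow0$ whenever $f_n\downarrow0$. This is implicit in \cite{CR}, and it allows one to put $T(|f|):=\sup_nT(|f|\wedge n)$. Functions with $T(|f|)=0$ are identified with $0$.

\begin{thm}\label{main}
Let $X$ be a B.f.s.
\begin{itemize}
\item[(a)] $[T,X]$ has the weak Banach-Saks property for every finite measure $\mu$ and every positive operator $T\colon L^\infty(\mu)\to X$ if and only if $X$ has the weak Banach-Saks property and contains no copy of $c_0$.
\item[(b)] $[T,X]$ has the subsequence splitting property for all such $\mu$ and $T$ if and only if $X$ has the subsequence splitting property.
\end{itemize}
\end{thm}

Thus, separability and the condition on $X^*$ are never needed, and (a) requires no splitting property at all. Example \ref{nossp} exhibits a space covered by (a) which fails the subsequence splitting property.

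For a kernel operator $T_Kf(x):=\int_0^1K(x,y)f(y)\,dy$ we can decide the question for each individual operator, even if $X$ contains $c_0$.

\begin{thm}\label{kernel}
Let $X$ be a B.f.s.\ on $[0,1]$ with the weak Banach-Saks property and let $K\ge0$ be a measurable kernel with $T_K(\chi_{[0,1]})\in X$. The following conditions are equivalent.
\begin{itemize}
\item[(i)] $[T_K,X]$ has the weak Banach-Saks property.
\item[(ii)] $[T_K,X]$ has the subsequence splitting property.
\item[(iii)] $[T_K,X]$ contains no copy of $c_0$.
\end{itemize}
\end{thm}

It remains to examine positivity. Without it, the role of $[T,X]$ is taken by the space $\lm$ of the vector measure $m\colon A\mapsto T(\chi_A)$, and $X$ can be any Banach space. The answer then involves the space $\op$ of all bounded operators from $c_0$ into $X$.

\begin{thm}\label{general}
Let $X$ be a Banach space.
\begin{itemize}
\item[(a)] $\lm$ has the weak Banach-Saks property for every $X$-valued measure $m$ with relatively compact range if and only if $\op$ has the weak Banach-Saks property.
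\item[(b)] $\lm$ has the weak Banach-Saks property for every $X$-valued measure $m$ if and only if $\op$ has the weak Banach-Saks property and every $X$-valued measure has relatively compact range.
\end{itemize}
\end{thm}

The conditions in (a) hold for all superreflexive spaces, but not for all reflexive spaces with the weak Banach-Saks property. Those in (b) hold for $\ell^p$ precisely when $1\le p<2$. In particular, there is a Hilbert space valued measure whose $L^1$-space fails the weak Banach-Saks property. These facts are proved in Section \ref{S-app}.

As in \cite{CR}, we work throughout with the spaces $\lm$. Sufficiency in Theorem \ref{main}(a) follows from an argument in the style of Scheff\'e's lemma, applied to the moduli of a weakly null sequence. Combining weak compactness of the moduli with convergence in measure of the means is an idea from the domination theory of Banach-Saks operators; see Flores and Tradacete, \cite{FT}, and especially Gao, Troitsky and Xanthos, \cite[Theorem 6.20]{GTX}. The obstruction caused by $c_0$ is modelled on the known bad behaviour of $c_0$-sums such as $c_0(L^1)$; see N\'u\~nez, \cite{Nu}. The counterexamples are built from independent random variables and Schreier's classical family of sets.

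\section{Preliminaries}\label{S-prelim}

Scalars are real, $B_X$ is the closed unit ball of $X$, and $\lambda$ is Lebesgue measure. By a B.f.s.\ we mean an ideal $E$ of measurable functions over a $\sigma$-finite measure space, equipped with a complete lattice norm. Convergence in measure refers to an equivalent probability measure. The norm is \textit{absolutely continuous} (a.c.) if every increasing, order bounded sequence converges. A set $W\subseteq E$ is \textit{almost order bounded} if for each $\varepsilon>0$ there is $0\le u\in E$ with $\sup_{f\in W}\|(|f|-u)^+\|\le\varepsilon$; these are the sets of uniformly a.c.\ norm in \cite{CR}. We say that $E$ has the \textit{subsequence splitting property} if it has a.c.\ norm and every bounded sequence has a subsequence $\{f_n\}$ for which there are pairwise disjoint sets $D_n$ making $\{f_n\chi_{D_n^c}\}$ almost order bounded.

We use the following standard facts; see \cite[\S\S1.a, 1.c]{LT} and \cite{AB}.
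\begin{itemize}
\item[(F1)] If the norm of $E$ is not a.c., then $E$ contains $\ell^\infty$ and so fails the weak Banach-Saks property.
\item[(F2)] $E$ contains no copy of $c_0$ if and only if all norm bounded increasing sequences converge, if and only if no disjoint positive sequence is equivalent to the basis of $c_0$.
\item[(F3)] If $E$ contains no copy of $c_0$, then the solid hull of a relatively weakly compact set is relatively weakly compact (Abramovich; \cite[Theorem 4.39]{AB}).
\item[(F4)] If $E$ has a.c.\ norm, then almost order bounded sets are relatively weakly compact, and an almost order bounded sequence which tends to zero in measure tends to zero in norm.
\end{itemize}

Vector measures are $\sigma$-additive and defined on $\sigma$-algebras. The facts which follow can be found in \cite{DU} and \cite[Chapter 3]{ORS}. Given a non-zero measure $m\colon\Sigma\to X$ on a set $\Omega$, we fix a Rybakov control measure $\eta$, normalized to be a probability. Then $\lm$ is a B.f.s.\ over $\eta$ with a.c.\ norm, the inclusions $L^\infty(\eta)\subseteq\lm\subseteq L^1(\eta)$ are continuous, and every functional on $\lm$ is given by an element of $L^1(\eta)$. Write $I_mf:=\int f\,dm$, let $d_{x^*}$ be the density of the scalar measure $x^*m$ with respect to $\eta$, and put $\mathcal D_m:=\{d_{x^*}:x^*\in B_{X^*}\}$. Then
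\begin{equation}\label{norm}
\|f\|_{\lm}=\sup_{d\in\mathcal D_m}\int|f|\,|d|\,d\eta=\sup_{|h|\le1}\|I_m(hf)\|_X.
\end{equation}
If $X$ is a Banach lattice and $m$ is positive, this reduces to
\begin{equation}\label{posnorm}
\|f\|_{\lm}=\|I_m(|f|)\|_X.
\end{equation}
The set $I_m(B_{L^\infty(\eta)})$ lies in the closed convex hull of $m(\Sigma)-m(\Sigma)$. The set $\mathcal D_m$ is absolutely convex and weakly compact in $L^1(\eta)$. By Schauder's theorem, it is norm compact exactly when $m(\Sigma)$ is relatively compact. If $X$ contains no copy of $c_0$, then neither does $\lm$, \cite{Cu}.

Suppose that $X$ is a B.f.s.\ with a.c.\ norm and $T\colon L^\infty(\mu)\to X$ is positive. Then $m_T(A):=T(\chi_A)$ is a positive vector measure, and
\begin{equation}\label{ident}
[T,X]=L^1(m_T)\quad\text{with equal norms}.
\end{equation}
Indeed, by \eqref{posnorm}, membership of $f$ in either space means that the increasing sequence $\{T(|f|\wedge n)\}$ converges in $X$.

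A theorem of Erd\H os and Magidor, \cite{EM}, shows that in a space with the weak Banach-Saks property every weakly convergent sequence has a subsequence \textit{all} of whose subsequences are Ces\`aro convergent to the weak limit. By Szlenk's theorem, \cite{Sz}, this applies to $L^1(\eta)$.

The \textit{Schreier family} $\sch$ consists of $\emptyset$ and the finite sets $F\subseteq\N$ with $|F|\le\min F$. It is closed under taking subsets and is compact in $\{0,1\}^\N$. We record two familiar tests.

\begin{lem}\label{tests}
Let $\{z_n\}$ be a bounded sequence in a Banach space.
\begin{itemize}
\item[(a)] If every subsequence has convex combinations of arbitrarily small norm, then $\{z_n\}$ is weakly null. This is the case if there are a compact space $L$ and a bounded, pointwise null sequence $\{\phi_n\}\subseteq C(L)$ with $\|\sum a_nz_n\|\le\|\sum a_n\phi_n\|_\infty$ for all finite sequences $a_n\ge0$.
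\item[(b)] If there is $c>0$ with $\|\sum_{n\in F}z_n\|\ge c|F|$ for all $F\in\sch$, then $\{z_n\}$ has no Ces\`aro null subsequence.
\end{itemize}
\end{lem}

\begin{proof}
(a) If $\{z_n\}$ is not weakly null, some functional is at least $1$ on a subsequence, and hence on its convex hull. For the second assertion, $\{\phi_n\}$ is weakly null by dominated convergence, and Mazur's theorem applies.

(b) Let $\sigma_k$ be the means of a subsequence $\{z_{n_i}\}$. Since $\{n_{k+1},\dots,n_{2k}\}\in\sch$, we have $\|2\sigma_{2k}-\sigma_k\|\ge c$.
\end{proof}

\section{The subsequence splitting property for $\lm$}\label{S-ssp}

Weis, \cite{We}, characterized the subsequence splitting property by the absence of $c_0$ from a certain part of an ultrapower. The next two lemmas are sequential versions of his criterion, which we prove directly.

\begin{lem}\label{noarray}
Let $X$ be a B.f.s.\ with the subsequence splitting property and let $\delta>0$. There is no array $\{x_{j,n}:1\le j\le n\}\subseteq X$ such that $\{x_{j,n}:n\ge j\}$ is almost order bounded for each $j$ and
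$$
\|x_{j,n}\|\ge\delta,\qquad \Big\|\sum_{i\le n}\pm x_{i,n}\Big\|\le1
$$
for all $j\le n$ and all signs. In particular, $X$ contains no copy of $c_0$.
\end{lem}

\begin{proof}
We may take the underlying measure $\nu$ to be a probability. Suppose that the array exists. By Khintchine's inequality, applied pointwise, the functions $y_n:=(\sum_{j\le n}x_{j,n}^2)^{1/2}$ are bounded in $X$. So, for $n$ in some infinite set $M$, there are pairwise disjoint sets $D_n$ and a single $0\le u\in X$ with $\|(y_n\chi_{D_n^c}-u)^+\|\le\delta/4$. Put $w_{j,n}:=|x_{j,n}|/\max\{y_n,u\}$, where $0/0:=0$. Then $\sum_{j\le n}w_{j,n}^2\le1$ and
$$
|x_{j,n}|\le w_{j,n}u+(y_n\chi_{D_n^c}-u)^++|x_{j,n}|\chi_{D_n}.
$$
For fixed $j$ the last term is norm null, by (F4). Hence, $\|w_{j,n}u\|\ge\delta/2$ for all large $n\in M$. Again by (F4), there is $c>0$ such that $\int w^2d\nu\ge c$ whenever $0\le w\le1$ and $\|wu\|\ge\delta/2$. Summing over $j\le J$, for a large $n\in M$, gives $Jc\le1$ for every $J$. This is absurd.

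A copy of $c_0$ would provide an array with $x_{j,n}$ independent of $n$.
\end{proof}

\begin{lem}\label{array}
If $\lm$ fails the subsequence splitting property, then there are $\delta>0$ and functions $u_{j,n}\ge0$, $1\le j\le n$, such that
$$
\sup_{n\ge j}\|u_{j,n}\|_\infty<\infty,\qquad \|u_{j,n}\|_{\lm}>\delta,\qquad \Big\|\sum_{i\le n}u_{i,n}\Big\|_{\lm}\le1 .
$$
\end{lem}

\begin{proof}
Take $f_n\ge0$ in the unit ball such that no subsequence splits. After passing to a subsequence, the limits
$$
\alpha(k,l):=\lim_n\|f_n\chi_{\{k<f_n\le l\}}\|,\qquad k<l\text{ in }\N,
$$
exist, and the $n$-th term is within $1/n$ of the limit whenever $l\le n$. The numbers $\alpha(k):=\sup_l\alpha(k,l)$ are non-increasing.

Suppose that $\alpha(k)\to0$. The functions $g_n:=f_n\chi_{\{f_n\le n\}}$ satisfy $\|(g_n-k)^+\|\le\alpha(k)+1/k$ for all $n$ and $k$, so they form an almost order bounded set. The sets $B_n:=\{f_n>n\}$ satisfy $\eta(B_n)\to0$. Thus, we can choose $n_1<n_2<\cdots$ with $\|f_{n_i}\chi_{C_i}\|\le1/i$, where $C_i:=\bigcup_{l>i}B_{n_l}$. The sets $D_i:=B_{n_i}\setminus C_i$ are pairwise disjoint and $f_{n_i}\chi_{D_i^c}\le g_{n_i}+f_{n_i}\chi_{C_i}$. So $\{f_{n_i}\}$ splits, a contradiction.

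Therefore, there are $\delta>0$ and $k_1<k_2<\cdots$ with $\alpha(k_j,k_{j+1})>\delta$ for all $j$. After passing to a further subsequence, $u_{j,n}:=f_n\chi_{\{k_j<f_n\le k_{j+1}\}}$ is the required array.
\end{proof}

Part (a) of the next result is \cite[Theorem 4]{CR} without its hypothesis on $X^*$.

\begin{thm}\label{ssp}
Let $m\colon\Sigma\to X$ be a vector measure.
\begin{itemize}
\item[(a)] If $X$ is a B.f.s.\ with the subsequence splitting property and $m(\Sigma)$ is almost order bounded, then $\lm$ has the subsequence splitting property.
\item[(b)] If $X$ is any Banach space and $m(\Sigma)$ is relatively compact, then $\lm$ has the subsequence splitting property if and only if it contains no copy of $c_0$.
\end{itemize}
\end{thm}

\begin{proof}
Suppose that $\lm$ fails the property, and take $\{u_{j,n}\}$ from Lemma \ref{array}.

(a) By \eqref{norm} there are $|h_{j,n}|\le1$ such that $x_{j,n}:=I_m(h_{j,n}u_{j,n})$ has norm greater than $\delta$. Also,
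$$
\Big\|\sum_{j\le n}\pm x_{j,n}\Big\|_X\le\Big\|\sum_{j\le n}u_{j,n}\Big\|_{\lm}\le1 .
$$
For fixed $j$, the vectors $x_{j,n}$ lie in a multiple of the closed convex hull of $m(\Sigma)-m(\Sigma)$, which is almost order bounded. This contradicts Lemma \ref{noarray}.

(b) Along a subsequence of the indices $n$ we have, for each $j$, that $u_{j,n}\to u_j\ge0$ weakly in $L^2(\eta)$, and hence weak$^*$ in $L^\infty(\eta)$. The convergence is uniform on the compact set $\{|d|:d\in\mathcal D_m\}$. By \eqref{norm}, $\|u_j\|\ge\delta$ and $\|\sum_{j\le J}u_j\|\le1$ for all $j$ and $J$. So $\lm$ contains $c_0$, by (F2). The other implication is in Lemma \ref{noarray}.
\end{proof}

\section{The weak Banach-Saks property for $\lm$}\label{S-wbs}

\begin{thm}\label{positive}
Let $X$ be a Banach lattice with the weak Banach-Saks property and let $m\colon\Sigma\to X$ be a positive vector measure. If $\lm$ contains no copy of $c_0$, in particular if $X$ contains none, then $\lm$ has the weak Banach-Saks property.
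\end{thm}

\begin{proof}
Let $f_n\to0$ weakly in $\lm$.

\textit{Step 1.} By (F3) we may assume that $|f_n|\to g\ge0$ weakly in $\lm$. Then $f_n\to0$ and $|f_n|\to g$ weakly in $L^1(\eta)$, while $I_m(|f_n|)\to I_mg$ weakly in $X$. Apply the Erd\H os-Magidor theorem to these three sequences in turn. For the resulting subsequence, the means
$$
a_n:=\frac1n\sum_{k=1}^nf_k,\qquad b_n:=\frac1n\sum_{k=1}^n|f_k|
$$
satisfy $a_n\to0$ and $b_n\to g$ in measure, and $\|I_m(b_n-g)\|_X\to0$.

\textit{Step 2.} The functions $(g-b_n)^+$ and $|a_n|\wedge g$ lie between $0$ and $g$ and tend to zero in measure. By (F4) they tend to zero in $\lm$. Since $(b_n-g)^+=(b_n-g)+(g-b_n)^+$, formula \eqref{posnorm} gives
$$
\|(b_n-g)^+\|_{\lm}\le\|I_m(b_n-g)\|_X+\|(g-b_n)^+\|_{\lm}\to0 .
$$
Finally, $|a_n|\le b_n$ implies that $|a_n|\le|a_n|\wedge g+(b_n-g)^+$. Hence, $a_n\to0$ in $\lm$.
\end{proof}

For a large class of measures the condition on $c_0$ is also necessary.

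\begin{thm}\label{obstruction}
Let $m$ be a non-atomic, Banach space valued measure with relatively compact range. If $\lm$ contains a copy of $c_0$, then it fails the weak Banach-Saks property.
\end{thm}

\begin{proof}
\textit{Step 1.} By (F2) and truncation, there are $\delta>0$ and disjoint bounded functions $u_j\ge0$ with $\|u_j\|\ge\delta$ and $\|\sum_{j\le J}u_j\|\le1$ for all $j$ and $J$.

As $\eta$ is non-atomic, it supports independent random variables $U_1,U_2,\dots$, uniformly distributed on $[0,1]$. If $\Phi$ is a bounded Borel function on $[0,1]^j$ and $q_1<\dots<q_j$, then
\begin{equation}\label{mixing}
\Phi(U_{q_1},\dots,U_{q_j})\to\int_{[0,1]^j}\Phi\quad\text{weak$^*$ in $L^\infty(\eta)$, as }q_1\to\infty .
\end{equation}
To see this, condition a test function on all the $U_q$ and approximate the result in $L^1(\eta)$ by a function of finitely many of them.

\textit{Step 2.} Let $\varphi_j:=j\big(\chi_{[0,1/(2j)]}-\chi_{(1/(2j),1/j]}\big)$, so that $\int\varphi_j=0$ and $\int|\varphi_j|=1$. Integrating only over the set where exactly one summand is non-zero, we obtain
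\begin{equation}\label{one}
\int_{[0,1]^j}\Big|\sum_{i=1}^j\varphi_j(t_i)\Big|\,dt\ge j\Big(1-\frac1j\Big)^{j-1}\ge\frac je .
\end{equation}
The convergence in \eqref{mixing} is uniform on the compact set $\{u_j|d|:d\in\mathcal D_m\}$. So, there are $p_1<p_2<\cdots$ such that
\begin{gather}
\int u_j|\varphi_j(U_q)|\,|d|\,d\eta\le\int u_j|d|\,d\eta+2^{-j},\qquad q\ge p_j,\ d\in\mathcal D_m,\label{up}\\
\Big\|u_j\sum_{q\in G}\varphi_j(U_q)\Big\|_{\lm}\ge\frac{j\delta}3,\qquad |G|=j,\ \min G\ge p_j.\label{low}
\end{gather}
Define $v_{j,n}:=u_j\varphi_j(U_{p_n})$ for $j\le n$, and $f_n:=\sum_{j\le n}v_{j,n}$.

\textit{Step 3.} By \eqref{norm} and \eqref{up} we have $\|\sum_{j\le J}\pm v_{j,n_j}\|\le2$ for every $J$, all signs and every choice of indices $n_j\ge j$. Hence, each $\psi\in\lm^*$ satisfies
$$
\sum_{j=1}^\infty\sup_{n\ge j}|\langle\psi,v_{j,n}\rangle|\le2\|\psi\| .
$$
For fixed $j$, \eqref{mixing} gives $\langle\psi,v_{j,n}\rangle\to0$. By dominated convergence for series, $\{f_n\}$ is weakly null.

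\textit{Step 4.} Let $F\in\sch$ have $j\ge1$ elements. Every $n\in F$ satisfies $n\ge j$. As the $u_i$ are disjoint, $|\sum_{n\in F}f_n|\ge|\sum_{n\in F}v_{j,n}|$. Now \eqref{low} yields $\|\sum_{n\in F}f_n\|\ge\delta|F|/3$, and Lemma \ref{tests}(b) finishes the proof.
\end{proof}

The first two results of the Introduction now follow.

\begin{proof}[Proof of Theorem \ref{main}]
Under either condition on $X$ its norm is a.c., so \eqref{ident} holds. Sufficiency in (a) is then Theorem \ref{positive}. Sufficiency in (b) follows from Theorem \ref{ssp}(a), because the range of $m_T$ lies in the order interval $[0,T(\chi_\Omega)]$.

For necessity, choose $0\le u\in X$ with maximal support, and a finite measure $\mu$ equivalent to the underlying measure on that support. For $Tf:=uf$, multiplication by $u$ is a lattice isometry of $[T,X]$ onto $X$. This settles (b). In case (a) it shows that $X$ has the weak Banach-Saks property, and hence a.c.\ norm. Suppose that $X$ contains $c_0$, and let $\{e_j\}$ be a positive sequence equivalent to the basis of $c_0$. With $J_j:=(2^{-j},2^{1-j}]$, the formula
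\begin{equation}\label{c0}
Tf:=\sum_{j=1}^\infty\Big(\int_{J_j}f\,d\lambda\Big)e_j
\end{equation}
defines a positive compact operator on $L^\infty([0,1])$. The measure $m_T$ is non-atomic, and the functions $2^j\chi_{J_j}$ span a copy of $c_0$ in $L^1(m_T)$. By Theorem \ref{obstruction}, $[T,X]$ fails the weak Banach-Saks property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kernel}]
By (F1), $X$ has a.c.\ norm. This alone makes $T_K\colon L^\infty\to X$ compact. Indeed, a sequence in $B_{L^\infty}$ has a weak$^*$ convergent subsequence $f_n\to f$. Since $K(x,\cdot)\in L^1$ for a.e.\ $x$, we have $T_Kf_n\to T_Kf$ a.e. As $|T_Kf_n|\le T_K(\chi_{[0,1]})$, the convergence is in norm, by (F4). So $m_{T_K}$ has relatively compact range. It is non-atomic, being absolutely continuous with respect to $\lambda$. In view of \eqref{ident}, Theorem \ref{ssp}(b) gives (ii)$\Leftrightarrow$(iii), Theorem \ref{positive} gives (iii)$\Rightarrow$(i), and Theorem \ref{obstruction} gives (i)$\Rightarrow$(iii).
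\end{proof}

\section{Vector measures which are not positive}\label{S-general}

We need the known reduction to disjoint sequences; see \cite{DSS}, \cite{FT} and the proof of \cite[Theorem 5]{CR}.

\begin{lem}\label{disjoint}
Let $E$ be a B.f.s.\ over a probability $\eta$, continuously included in $L^1(\eta)$ and having the subsequence splitting property. If every disjoint weakly null sequence in $E$ has a Ces\`aro null subsequence, then $E$ has the weak Banach-Saks property.
\end{lem}

\begin{proof}
Split a subsequence of a weakly null sequence as $g_n+h_n$, with $\{g_n\}$ almost order bounded and $\{h_n\}$ disjoint. Both are relatively weakly compact, by (F4). Being disjoint and uniformly integrable, $\{h_n\}$ is norm null in $L^1(\eta)$. Hence, $\{h_n\}$ is weakly null in $E$, and so is $\{g_n\}$. Pass to a subsequence such that all subsequences of $\{g_n\}$ are Ces\`aro null in $L^1(\eta)$, and so in $E$, by (F4). Then apply the hypothesis to $\{h_n\}$.
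\end{proof}

\begin{thm}\label{noncompact}
Let $m\colon\Sigma\to X$ be a Banach space valued measure whose range is not relatively compact. Then there is an $X$-valued measure $\tilde m$, with range in $I_m(B_{L^\infty(\eta)})$, such that $L^1(\tilde m)$ fails the weak Banach-Saks property.
\end{thm}

\begin{proof}
The atomic part of $m$ has compact range, so we may assume that $\eta$ is non-atomic.

\textit{Step 1.} We find $\delta>0$ and independent, symmetric, $\{\pm1\}$-valued random variables $r_i$ with $\|I_mr_i\|\ge\delta$.

Since $\mathcal D_m$ is absolutely convex and weakly compact but not norm compact, it contains a weakly null sequence whose $L^1(\eta)$-norms are at least $3\delta$, for some $\delta>0$. Suppose that $r_1,\dots,r_{i-1}$ are chosen. Let $\pi$ be the finite partition which they generate and $\E_\pi$ the associated conditional expectation. There is $d\in\mathcal D_m$ with $\|d\|_1\ge3\delta$ and $\|\E_\pi d\|_1\le\delta$. Let $c$ be a function which is constant on each $A\in\pi$, and equal there to a median of $d$ on $A$. By non-atomicity, each $A$ splits into two sets of equal measure, with $d\ge c$ on the first and $d\le c$ on the second. Let $r_i$ be $1$ on the first halves and $-1$ on the second. It is independent of $r_1,\dots,r_{i-1}$, and $\int r_i\,d\,d\eta=\|d-c\|_1$. Moreover,
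$$
3\delta\le\|d-c\|_1+\|\E_\pi(c-d)\|_1+\|\E_\pi d\|_1\le2\|d-c\|_1+\delta .
$$
Hence, $\|I_mr_i\|\ge\|d-c\|_1\ge\delta$.

\textit{Step 2.} Relabel these variables as $\{r_F:F\in\sch\}$. Let $\Sigma_n$ be the $\sigma$-algebra generated by $\{r_F:n\in F\}$, and put $Q_nh:=\E(h\,|\,\Sigma_n)-\int h\,d\eta$. For $B\subseteq\Omega\times\N$ with sections $B_n\in\Sigma$, define
\begin{equation}\label{tilde}
\tilde m(B):=I_m\Big(\sum_{n=1}^\infty2^{-n}Q_n\chi_{B_n}\Big).
\end{equation}
The function in parentheses is bounded by $1$, and it tends to zero in $L^2(\eta)$ along any sequence of sets decreasing to $\emptyset$. By (F4), $\tilde m$ is $\sigma$-additive. For $f_n:=2^n\chi_{\Omega\times\{n\}}$ and finitely many scalars $a_n$, formula \eqref{norm} gives
\begin{equation}\label{tnorm}
\Big\|\sum a_nf_n\Big\|_{L^1(\tilde m)}=\sup_{|h_n|\le1}\Big\|I_m\Big(\sum a_nQ_nh_n\Big)\Big\|_X .
\end{equation}
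If $n\in F\in\sch$, then $Q_nr_F=r_F$. Taking $h_n=r_F$ shows that $\|\sum_{n\in F}f_n\|\ge\delta|F|$. By Lemma \ref{tests}(b), it remains to prove that $\{f_n\}$ is weakly null.

\textit{Step 3.} Let $a=\{a_n\}$ be convex coefficients and $s(a):=\sup_{F\in\sch}\sum_{n\in F}a_n$. Let $|h_n|\le1$ and $h:=\sum a_nQ_nh_n$, so that $|h|\le2$. The Walsh functions $w_{\mathcal G}:=\prod_{F\in\mathcal G}r_F$, for finite non-empty $\mathcal G\subseteq\sch$, are orthonormal. On $L^2(\eta)$, the operator $Q_n$ is the orthogonal projection onto the closed span of those with $n\in\bigcap\mathcal G$. Since $\bigcap\mathcal G\in\sch$, the inequalities of Cauchy-Schwarz and Bessel give
$$
\|h\|_2^2=\sum_{\mathcal G}\Big(\sum_{n\in\bigcap\mathcal G}a_n\langle h_n,w_{\mathcal G}\rangle\Big)^2
\le s(a)\sum_na_n\sum_{\mathcal G}\langle h_n,w_{\mathcal G}\rangle^2\le s(a).
$$
By (F4) and \eqref{tnorm}, $\|\sum a_nf_n\|\to0$ as $s(a)\to0$. The functions $F\mapsto\chi_F(n)$ are weakly null in $C(\sch)$, so every infinite subset of $\N$ supports convex coefficients with $s(a)$ arbitrarily small. Lemma \ref{tests}(a) now applies.
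\end{proof}

Take, for instance, $m(A):=\chi_A\in L^2([0,1])$. Then \eqref{tilde} is a positive measure minus a positive measure with one-dimensional range. It satisfies every hypothesis of \cite[Theorem 6]{CR} except positivity.

\begin{proof}[Proof of Theorem \ref{general}]
Part (b) follows from (a) and Theorem \ref{noncompact}. In the proof of (a), the ball $B_{X^*}$ carries the weak$^*$ topology.

\textit{Sufficiency.} Since $\mathcal L(c_0,c_0)$ contains $\ell^\infty$, the space $X$ contains no copy of $c_0$. Let $m$ have relatively compact range. By Theorem \ref{ssp}(b) and Lemma \ref{disjoint}, it suffices to consider a disjoint weakly null sequence $\{h_n\}\subseteq\lm$. After truncation, with errors tending to zero, each $h_n$ is bounded. Put $\theta:=\sum_n\operatorname{sign}(h_n)$. For each $x^*\in X^*$ the function $\theta|d_{x^*}|$ defines a functional on $\lm$, and so $\|h_nd_{x^*}\|_1\to0$.

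The set $h_n\mathcal D_m$ is compact in $L^1(\eta)$. Hence, there is a finite partition $\pi_n$ with $\|h_nd-\E_{\pi_n}(h_nd)\|_1\le1/n$ for all $d\in\mathcal D_m$. The functions
$$
\phi_n(x^*):=\|\E_{\pi_n}(h_nd_{x^*})\|_1=\sum_{A\in\pi_n}|\langle x^*,I_m(h_n\chi_A)\rangle|
$$
form a bounded, pointwise null sequence in $C(B_{X^*})$. Index the basis of $c_0$ by the pairs $(n,A)$ with $A\in\pi_n$. Let $S_n\in\op$ send $e_{(n,A)}$ to $I_m(h_n\chi_A)$, for $A\in\pi_n$, and all other basis vectors to $0$. The $S_n$ act on disjoint sets of coordinates, so
\begin{equation}\label{Sn}
\Big\|\sum a_nS_n\Big\|=\Big\|\sum|a_n|\phi_n\Big\|_\infty,\qquad \phi_n(x^*)=\|S_n^*x^*\|_{\ell^1}.
\end{equation}
By Lemma \ref{tests}(a), $\{S_n\}$ is weakly null. Let $\{S_{n_i}\}$ be a Ces\`aro null subsequence. From \eqref{norm} and \eqref{Sn} we get
$$
\Big\|\sum_{i\le k}h_{n_i}\Big\|_{\lm}\le\Big\|\sum_{i\le k}S_{n_i}\Big\|+\sum_{i\le k}\frac1{n_i}=o(k).
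$$

\textit{Necessity.} The construction \eqref{c0} makes sense for a copy of the basis of $c_0$ in any Banach space. So, by Theorem \ref{obstruction}, $X$ contains no copy of $c_0$. By the Bessaga-Pe\l czy\'nski theorem, $\sum_iSe_i$ then converges unconditionally for every $S\in\op$. Thus, $S$ is a norm limit of operators which vanish on all but finitely many $e_i$.

Let $\{S_n\}$ be weakly null in $\op$. We may assume that $S_ne_i=0$ for $i>k_n$. By the Schur property of $\ell^1$, the continuous functions $\phi_n(x^*):=\|S_n^*x^*\|_{\ell^1}$ tend to zero pointwise. On the subsets of $\{(n,i):i\le k_n\}$ define
$$
m(B):=\sum_n2^{-n}\sum_{i:(n,i)\in B}S_ne_i .
$$
This is a uniform limit of finitely supported measures, so it is $\sigma$-additive and has relatively compact range. Let $f_n$ be $2^n$ times the characteristic function of $\{n\}\times\{1,\dots,k_n\}$. Then
$$
\Big\|\sum a_nf_n\Big\|_{\lm}=\Big\|\sum|a_n|\phi_n\Big\|_\infty\ge\Big\|\sum a_nS_n\Big\| .
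$$
By Lemma \ref{tests}(a), $\{f_n\}$ is weakly null. So it has a Ces\`aro null subsequence, and the corresponding subsequence of $\{S_n\}$ is Ces\`aro null.
\end{proof}

\section{Applications}\label{S-app}

Theorem \ref{main} applies to the Volterra, Riemann-Liouville, Poisson, Sobolev and Ces\`aro kernels listed in \cite[\S4]{CR}, now with non-reflexive target spaces. Recall that a rearrangement invariant (r.i.) space on $[0,1]$ without copies of $c_0$ has the subsequence splitting property, \cite{We}. For such $X$, every $[T,X]$ therefore has that property, and it has the weak Banach-Saks property as soon as $X$ does. This covers all separable Lorentz spaces $\Lambda_\varphi$, \cite[Theorem 5.7]{DSS}, such as $L^{p,1}$ and $L\log L$. For the Ces\`aro operator there is a converse.

\begin{cor}\label{cesaro}
Let $X$ be a r.i.\ space on $[0,1]$ with a.c.\ norm on which $\ces$ is bounded. Then $[\ces,X]$ has the weak Banach-Saks property if and only if $X$ has the weak Banach-Saks property and contains no copy of $c_0$.
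\end{cor}

\begin{proof}
Only necessity remains. Let $\{x_n\}\subseteq X$ be disjoint and normalized. Denote by $t_n$ the measure of the support of $x_n$ and by $x_n^*$ its decreasing rearrangement. Pass to a subsequence with $2t_{n+1}<t_n$ and $\|x_n^*\chi_{[0,2t_{n+1}]}\|\le2^{-n-1}$. Put $y_n:=x_n^*\chi_{(t_{n+1},t_n]}$ and $y_n':=x_n^*\chi_{(2t_{n+1},t_n]}$. Then $\ces y_n\ge y_n'/2$ and, by rearrangement invariance,
$$
\Big\|\sum a_ny_n\Big\|_X\le\Big\|\sum a_nx_n\Big\|_X\le\Big\|\sum a_ny_n'\Big\|_X+\frac12\max|a_n| .
$$
Since $\max|a_n|\le\|\sum a_nx_n\|_X$, it follows that
$$
\frac14\Big\|\sum a_nx_n\Big\|_X\le\Big\|\sum a_ny_n\Big\|_{[\ces,X]}\le\|\ces\|\,\Big\|\sum a_nx_n\Big\|_X .
$$
So every disjoint normalized sequence in $X$ has a subsequence equivalent to a sequence in $[\ces,X]$.

Let $[\ces,X]$ have the weak Banach-Saks property. As in the proof of Theorem \ref{kernel}, Theorem \ref{obstruction} shows that it contains no copy of $c_0$. By (F2) neither does $X$, which therefore has the subsequence splitting property. Disjoint weakly null sequences in $X$ have Ces\`aro null subsequences by the previous paragraph, and Lemma \ref{disjoint} applies.
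\end{proof}

Next we examine the conditions in Theorem \ref{general}. The following proof adapts the classical Banach-Saks argument for uniformly smooth spaces.

\begin{cor}\label{super}
If $X$ is superreflexive and $m\colon\Sigma\to X$ has relatively compact range, then $\lm$ has the subsequence splitting property and the weak Banach-Saks property.
\end{cor}

\begin{proof}
By Theorems \ref{ssp}(b) and \ref{general}(a), it suffices to show that $\op$ has the weak Banach-Saks property. Give $X$ an equivalent uniformly smooth norm, and let $Jx$ be the norming functional of $x\ne0$. The map $J$ is norm continuous, and for each $\varepsilon>0$ there is $R\ge1$ such that
$$
\|x+z\|\le\|x\|+\langle Jx,z\rangle+\varepsilon,\qquad \|x\|\ge R,\ \|z\|\le1 .
$$
Let $\{S_n\}$ be weakly null in the unit ball of $\op$. Each $S_n$ is compact and, by the Schur property, $\|S_n^*x^*\|\to0$ uniformly on norm compact subsets of $X^*$. So we can choose $n_1<n_2<\cdots$ with $\|S_{n_k}^*Jx\|\le1/k$ for all $x\in(\sum_{i<k}S_{n_i})(B_{c_0})$ of norm at least $1$. Then $s_k:=\|\sum_{i\le k}S_{n_i}\|$ satisfies $s_k\le\max\{R+1,\,s_{k-1}+1/k+\varepsilon\}$. Hence, $\limsup s_k/k\le\varepsilon$ for every $\varepsilon>0$.
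\end{proof}

For example, let $G$ be a compact abelian group and let $\nu$ be a \textit{signed} measure on $G$ whose Fourier-Stieltjes transform vanishes at infinity. For $1<p<\infty$, the measure $A\mapsto\chi_A*\nu\in L^p(G)$ has relatively compact range, \cite[Proposition 7.58]{ORS}. So its $L^1$-space has both properties; \cite{CR} obtained this for $\nu\ge0$ and metrizable $G$.

For $1\le p<2$, every operator from an $L^\infty$-space into $\ell^p$ is compact, \cite{Ro}. Moreover, $\mathcal L(c_0,\ell^p)$ has the weak Banach-Saks property. For $p>1$ this was just proved. For $p=1$, if $\{S_n\}$ is weakly null and $\xi_n\in B_{c_0}$, then $\{S_n\xi_n\}$ is weakly null and hence norm null, so $\|S_n\|\to0$. On the other hand, for $p\ge2$ the Rademacher coefficients of $\chi_A$ define an $\ell^p$-valued measure whose range is not relatively compact. Thus, \textit{$\lm$ has the weak Banach-Saks property for all $\ell^p$-valued $m$ if and only if $p<2$.}

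\medskip

We end with two examples. The first, a tree space in the spirit of Schachermayer, \cite{Sc}, shows that $\op$ cannot be replaced by $X$ in Theorem \ref{general}(a), even for reflexive $X$.

\begin{exa}\label{tree}
Let $\sch_k:=\{F\in\sch:F\neq\emptyset,\ \min F=k\}$, and let $X_k$ be $\ell^2(\sch_k)$ with the norm
$$
\|x\|:=\max\Big\{\|x\|_2,\ \sup_{F\in\sch_k}\sum_{n\in F}|x(F\cap[1,n])|\Big\}\le\sqrt k\,\|x\|_2 .
$$
The $\ell^2$-sum $X$ of the $X_k$ is a reflexive sequence lattice. It has the weak Banach-Saks property, since this passes to $\ell^2$-sums, \cite{Pa}, \cite{Kr}.

Let $\mathcal G_n$ be the finite set of all non-empty $G\in\sch$ with $\max G=n$. No set has two initial segments in $\mathcal G_n$. Hence, the unit vectors $e_G$, $G\in\mathcal G_n$, are an orthonormal basis of a Euclidean subspace $H_n\subseteq X$. Let $\varepsilon_G$ be the coordinate functions on $\Delta_n:=\{\pm1\}^{\mathcal G_n}$, with its uniform probability, and define
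$$
S_nh:=\sum_{G\in\mathcal G_n}\E(h\varepsilon_G)\,e_G,\qquad h\in\ell^\infty(\Delta_n).
$$
Then $\|S_n\|\le1$ and $S_n\varepsilon_G=e_G$. Identify $c_0$ with the $c_0$-sum of the spaces $\ell^\infty(\Delta_n)$ and let $S_n$ act on the $n$-th summand, so that \eqref{Sn} holds. The $H_n$ are disjointly supported and $X$ is reflexive, so $\|S_n^*x^*\|\le\|x^*|_{H_n}\|\to0$. By Lemma \ref{tests}(a), $\{S_n\}$ is weakly null. However, for $F\in\sch$,
$$
\Big\|\sum_{n\in F}S_n\Big\|\ge\Big\|\sum_{n\in F}e_{F\cap[1,n]}\Big\|_X\ge|F| .
$$
So $\op$ fails the weak Banach-Saks property.
\end{exa}

Lattices which contain no $c_0$ and fail the subsequence splitting property go back to Figiel, Ghoussoub and Johnson, \cite{FGJ}. The following one has the weak Banach-Saks property, so Theorem \ref{main}(a) applies to it. It also shows that the hypothesis on $m(\Sigma)$ cannot be dropped from Theorem \ref{ssp}(a), since the space $Z$ below has the subsequence splitting property, by a gliding hump argument.

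\begin{exa}\label{nossp}
Write functions on $\Omega:=\N\times[0,1]^\N$ as sequences $f=(f_j)$, and let $\E$ denote integration over $[0,1]^\N$. Choose $\psi_j\colon[0,1]\to\{0,\pm1\}$ with $\int\psi_j=0$ and $\int|\psi_j|=4^{-j}$, and put $\psi_{j,n}(t):=\psi_j(t_n)$. Let $Z:=(\bigoplus_n\ell^\infty_n)_{\ell^2}$, with coordinates $(j,n)$, $j\le n$, and define
$$
m(B):=\big(\E(\chi_{B_j}\psi_{j,n})\big)_{j\le n}\in Z .
$$
By Bessel's inequality, the part of $m(B)$ with a fixed $j$ has norm at most $2^{-j}\|\chi_{B_j}\|_2$. So $m$ is a vector measure. As $Z$ is reflexive, $X:=\lm$ contains no copy of $c_0$. Its norm is $\|f\|=\sup_{z\in B_{Z^*}}N(f,z)$, where
$$
N(f,z):=\sum_j\E\Big(|f_j|\,\Big|\sum_{n\ge j}z_{j,n}\psi_{j,n}\Big|\Big).
$$

\textit{Step 1: $X$ fails the subsequence splitting property.} Let $x_{j,n}$ have $j$-th component $4^j|\psi_{j,n}|$ and all other components zero. Then $0\le x_{j,n}\le4^j$ and $\|x_{j,n}\|\ge1$. For $z\in B_{Z^*}$, independence gives
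$$
N\Big(\sum_{j\le n}x_{j,n},z\Big)\le\sum_{j\le n}|z_{j,n}|+\sum_{j\le n}\E\Big|\sum_{l\ge j,\,l\ne n}z_{j,l}\psi_{j,l}\Big|\le1+\sum_j2^{-j}=2 .
$$
Apply Lemma \ref{noarray} to $\{x_{j,n}/2\}$.

\textit{Step 2: an auxiliary operator.} Call $f$ \textit{elementary} if it is bounded, has finitely many non-zero components, and depends on finitely many $t_n$. Such functions are dense in $X$, by (F4). For elementary $f$ put $Rf:=(2^{-j}\E f_j)_j$. Given a finitely supported $\zeta\in B_{\ell^2}$, choose disjoint sets $G_j$ of $4^j$ indices $n\ge j$ on which $f$ does not depend. Let $z_{j,n}:=2^{-j}\zeta_j$ for $n\in G_j$, and $z_{j,n}:=0$ otherwise. Then $z\in B_{Z^*}$ and, as in \eqref{one}, $\E|\sum_{n\in G_j}\psi_{j,n}|\ge1/e$. Hence, $N(f,z)\ge|\langle Rf,\zeta\rangle|/e$. So $R$ extends to an operator $X\to\ell^2$ of norm at most $e$.

\textit{Step 3: if $0\le h_i\to h$ weakly in $X$, then there is a subsequence such that the means $\sigma_k$ of any further subsequence satisfy $\limsup\|\sigma_k\|\le(1+e)\|h\|$.}

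We may assume that the $h_i$ are elementary, that $\|h_i\|\le C$, and that all subsequences of $\{Rh_i\}$ are Ces\`aro convergent to $Rh$. We have $N(h_i,z)\to N(h,z)$ for each $z$, and hence uniformly on bounded subsets of finite-dimensional subspaces of $Z^*$. So, after passing to a subsequence, there are $0=l_0<l_1<\cdots$ such that $h_i$ depends only on $t_1,\dots,t_{l_i}$, and $N(h_i,z)\le\|h\|+1/i$ for all $z\in B_{Z^*}$ supported where $n\le l_{i-1}$.

Given any $z\in B_{Z^*}$, split it according to whether $n\le l_{i-1}$, $l_{i-1}<n\le l_i$ or $n>l_i$, and call the middle part $z^{(i)}$. Using independence for the last part, we obtain
$$
N(h_i,z)\le\|h\|+\frac1i+C\|z^{(i)}\|+\langle Rh_i,\zeta\rangle,\qquad \zeta_j:=\Big(\sum_nz_{j,n}^2\Big)^{1/2}.
$$
Here $\sum_i\|z^{(i)}\|^2\le1$ and $\|\zeta\|_2\le1$. Averaging and taking the supremum over $z$ gives
$$
\|\sigma_k\|\le\|h\|+\frac1k\sum_{i\le k}\frac1i+\frac C{\sqrt k}+\|R\sigma_k\|_2,
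$$
and the right side tends to $\|h\|+\|Rh\|_2\le(1+e)\|h\|$.

\textit{Step 4: $X$ has the weak Banach-Saks property.} Let $g_i\to0$ weakly. By (F3) and diagonalization, we may assume that $(|g_i|-q)^+\to w_q$ weakly, for each $q\in\N$. The $w_q$ decrease, and $\int w_q\,d\eta\to0$ because $\{g_i\}$ is uniformly integrable. So $\|w_q\|\to0$. Apply Step 3 for every $q$, diagonalize, and then use Szlenk's theorem. We obtain a subsequence whose means $a_k$ tend to zero in measure, and to which the estimate of Step 3 applies for every $q$. Since
$$
|a_k|\le|a_k|\wedge q+\frac1k\sum_{i\le k}(|g_i|-q)^+,
$$
(F4) gives $\limsup_k\|a_k\|\le(1+e)\|w_q\|$ for every $q$. Hence, $a_k\to0$ in $X$.
\end{exa}

\end{document}
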